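\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
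\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Curve counting in toric threefolds in every genus]{Curve counting in toric threefolds in every genus:\\ enumerative, tropical, and virtual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count smooth curves of arbitrary genus in $\PP^3$ and in every toric surface bundle over $\PP^1$. The curves are required to pass through general points of one fibre and to meet general rulings of the horizontal boundary. The generating polynomial of these counts is a single coefficient in a product of Ruijsenaars--Schneider Hamiltonians and their Poisson brackets. For $\PP^3$, $(\PP^1)^3$ and many other targets, it is also a positive sum over floor diagrams. Finally, we show that the corresponding logarithmic Gromov--Witten invariants are the Gopakumar--Vafa transform of the counts. This is a logarithmic Getzler--Pandharipande relation in all genera.
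\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Tropical geometry computes the actual number of algebraic curves in a toric variety in three settings: on surfaces \cite{Mi05}, in genus zero \cite{NS06}, and, by recent work of Cela--Koyama, in genus one \cite{CK26}. For threefolds, Koyama has compared the genus one count with its logarithmic Gromov--Witten counterpart \cite{Ko26}. When the genus is at least two and the dimension at least three, the available formulas either compute virtual invariants or leave out superabundant curves.

This paper solves a family of counting problems in dimension three with no restriction on the genus. Let $S$ be a smooth projective toric surface and let $t\colon X\to\PP^1$ be a toric $S$-bundle. The rays of $X$ are generated by $(v,0)$, for $v$ a ray generator of $S$, together with $(0,0,1)$ and $(-c_1,-c_2,-1)$ for some $c=(c_1,c_2)\in\ZZ^2$. Denote the corresponding divisors by $D_v$, $F_0$ and $F_\infty$.

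Let $\beta$ be a curve class with $d=\beta\cdot F_\infty>0$ and $\beta\cdot D_v\geq0$ for all $v$. List each $v$ exactly $\beta\cdot D_v$ times, obtaining
\[
\bv=(v_1,\dots,v_s),\qquad v_i=(a_i,b_i),\qquad v_1+\dots+v_s=dc.
\]
Curves of class $\beta$ have expected dimension $n=2d+s$ in every genus. Choose general points $\Gamma_1,\dots,\Gamma_d\in F_\infty$ and general $t_1,\dots,t_s\in\CC$, and put $Z_i=D_{v_i}\cap\{t=t_i\}$. We ask:
\begin{center}
(Q) How many smooth curves of genus $g$ and class $\beta$ contain every $\Gamma_j$ and meet every $Z_i$?
\end{center}
Curves with a component in the toric boundary are excluded. Let $N_g$ be the number of connected solutions of genus $g$, and set
\[
\mathsf Z_\bv(\zeta)=\sum_C\zeta^{\,d-\chi(\cO_C)},
\]
where the sum is over all solutions, connected or not. The polynomials $\mathsf Z_\bv$ determine the numbers $N_g$ by the usual inclusion--exclusion over components.

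The basic example has $c=(1,1)$, with $\bv$ consisting of $d$ copies each of $(1,0)$ and $(0,1)$. Then $X$ is the blowup of $\PP^3$ along a line that the curves avoid. The number $N_g$ counts space curves of degree $d$ and genus $g$ that have a given general plane section and meet $d$ lines from each of two plane pencils.

\subsection{A closed formula}

Take variables $\sx_1,\dots,\sx_d,\sy_1,\dots,\sy_d$ with Poisson bracket $\{\sx_j,\sy_j\}=\sx_j\sy_j$, all other pairs of variables commuting. For $j<k$ put
\[
f_{jk}=f_{kj}=1+\zeta\,\frac{\sx_j\sx_k}{(\sx_j-\sx_k)^2}=1+\zeta\sum_{\ell\geq1}\ell\,(\sx_j/\sx_k)^\ell .
\]
We work in the ring $\mathcal R=\QQ[\zeta][[\sx_1/\sx_2,\dots,\sx_{d-1}/\sx_d]][\sx_j^{\pm1},\sy_j^{\pm1}]$. For a primitive vector $v=(a,b)$ with $|b|\leq1$, define
\[
\theta_v=\sum_{j=1}^d\sx_j^a\,\sy_j^b\prod_{k\neq j}f_{jk}^{|b|/2}.
\]
The functions $\theta_{(0,\pm1)}$ are the Hamiltonians of Ruijsenaars and Schneider \cite{RS86}. If $|b|\geq2$, there is a unique decomposition $v=v'+v''$ with $v'\wedge v''=1$ in which both second coordinates are nonzero and have the sign of $b$. We then define recursively
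\[
\theta_v=\{\theta_{v'},\theta_{v''}\}.
\]

\begin{mainthm}\label{thmA}
For every $X$ and $\beta$ as above, problem \textup{(Q)} has finitely many solutions, each of multiplicity one, and
\[
\mathsf Z_\bv(\zeta)=\text{the coefficient of }\ (\sx_1\cdots\sx_d)^{c_1}(\sy_1\cdots\sy_d)^{c_2}\ \text{ in }\ \theta_{v_1}\theta_{v_2}\cdots\theta_{v_s}.
\]
\end{mainthm}

\subsection{A correspondence theorem}

Suppose that $|b_i|\leq1$ for all $i$. In a suitable basis, this holds for every class when $S$ is a Hirzebruch surface or a toric del Pezzo surface.

\begin{definition}\label{def:diagram}
A \emph{floor diagram} of type $\bv$ has floors $1,\dots,d$, and consists of:
\begin{enumerate}
\item a map $\sigma\colon\{1,\dots,s\}\to\{1,\dots,d\}$ such that $\sum_{\sigma(i)=j}b_i=c_2$ for each $j$;
\item for each $j<k$, weights $\ell_e\in\ZZ_{\geq0}$ on a set $E_{jk}$ of
$m_{jk}=\frac12\sum_{\sigma(i)\in\{j,k\}}|b_i|$
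labelled edges from $j$ to $k$.
\end{enumerate}
Let $\mathrm{out}_j$ and $\mathrm{in}_j$ be the total weights leaving and entering $j$. We require the balancing condition
\[
\sum_{\sigma(i)=j}a_i+\mathrm{out}_j-\mathrm{in}_j=c_1\qquad\text{for each }j.
\]
Edges of positive weight are \emph{elevators}. Connectedness and genus refer to the graph of floors and elevators. The \emph{multiplicity} of the diagram is the product of the weights of its elevators.
\end{definition}

\begin{mainthm}\label{thmB}
Suppose that $|b_i|\leq1$ for all $i$. For every $g$, the number $N_g$ is the number of connected floor diagrams of type $\bv$ and genus $g$, counted with multiplicity.
\end{mainthm}

More precisely, when the points $\Gamma_j$ are stretched in one direction, every solution degenerates to a floor diagram, and the multiplicity of a diagram is its number of lifts (Proposition~\ref{prop:lift}).

\subsection{A logarithmic Getzler--Pandharipande relation in all genera}

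Let $L_g$ be the connected genus $g$ logarithmic Gromov--Witten invariant \cite{AC14,GS13} of $X$, relative to its toric boundary, for the same conditions. There are $n$ labelled markings with transverse contact. Those on $F_\infty$ carry point classes, those on the divisors $D_{v_i}$ carry the classes $[Z_i]$, and those on $F_0$ are unconstrained.

\begin{mainthm}\label{thmC}
For every $X$ and $\beta$ as above,
\[
\sum_{g\geq0}L_g\,u^{2g-2+n}=d!\,\sum_{g\geq0}N_g\,\bigl(2\sin(u/2)\bigr)^{2g-2+n}.
\]
\end{mainthm}

In genus one this reads $N_1=L_1/d!+\frac{n-2}{24}N_0$. For $\PP^3$ the last coefficient is $\frac{2d-1}{12}$, as in the formula of Getzler and Pandharipande \cite{Ge97}. Koyama's relation \cite[Theorem A]{Ko26} concerns interior conditions, so neither result contains the other.

\subsection{Motivation and prior work}

The obstacle to a correspondence theorem in higher genus is that superabundant tropical curves need not lift. In genus one, lifting is governed by well-spacedness \cite{RSW19,Sp14}. Non-superabundant curves are understood in every genus \cite{MR20,Ni09}, but in general they account for only part of a count. Vakil's recursion for projective space \cite{Va00} covers genus zero and one. On the virtual side, all-genus results for toric threefolds are due to Parker \cite{Par17}, Bousseau \cite{Bou19} and Maulik--Ranganathan \cite{MR26}.

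Floor diagrams were introduced by Brugall\'e--Mikhalkin \cite{BM07,BM08}. As explained in \cite{Ko26}, stretching the conditions does not usually force a positive genus space curve to be floor decomposed, and the multiplicities are hard to determine. The key observation here is that stretching a \emph{whole fibre} of the curve does force a decomposition (Lemma~\ref{lem:split}). Moreover, each floor has degree one over $\PP^1$. The lifts can then be counted directly, whether or not the tropical curve is superabundant. To reach arbitrary $S$, we let boundary points collide and take residues, and each residue produces a Poisson bracket.

Several ideas are borrowed. Viewing covers of $\PP^1$ as rational curves in a symmetric product or Hilbert scheme in order to count them goes back to Graber \cite{Gr01}. Proposition~\ref{prop:etale} is a version of the principle that a rational curve through a general point is free \cite{KMM92}, expressed through normal bundles as in \cite{Pe87}. From this point of view, (Q) is an analogue for $\Sym^d(\CC^*)^2$ of the naive counts in the Frobenius structure conjecture of Gross--Hacking--Keel, studied by Keel--Yu \cite{KY23}. This suggested looking for a coefficient in a product of theta functions, although their theorem does not apply to this singular variety. The recursion for $\theta_v$ has the form of the Goldman bracket \cite{Go86} and of a relation in the elliptic Hall algebra \cite{BS12}. The sine factor in Theorem~\ref{thmC} is Pandharipande's degenerate contribution \cite{Pa99}.

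\subsection{Further work}

Our conditions lie on the toric boundary. We do not count higher genus curves meeting general interior points and curves, as \cite{CK26,Ko26} do in genus one. That problem has further difficulties. In $\PP^3$, the union of a plane quartic and an incident rational curve moves in $4d$ dimensions, so reducible solutions appear from genus three onwards. It would also be interesting to allow tangency with the divisors $D_v$, and to find a positive formula when some $|b_i|\geq2$.

\subsection{Notation and conventions}

All fields contain $\CC$. We write $T$ for the torus of $S$ and $x,y$ for its coordinates. The open stratum of $F_\infty$ is identified with $T$ by $x'=xt^{-c_1}$ and $y'=yt^{-c_2}$. We write $\Gamma=(\Gamma_j)\in T^d$ and $\Gamma_j=(\xi_j,\eta_j)$. A tilde denotes reduction modulo the maximal ideal of a valuation ring.

\subsection{Outline}

Section~\ref{sec:covers} proves finiteness and the splitting lemma. Theorems~\ref{thmB}, \ref{thmA} and~\ref{thmC} are proved in Sections~\ref{sec:floors}, \ref{sec:residues} and~\ref{sec:virtual} respectively. Section~\ref{sec:examples} gives examples and independent checks.

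\section{Covers of the line}\label{sec:covers}

\subsection{The moduli space}

\begin{definition}
A \emph{cover of type $\bv$} consists of a smooth projective curve $C$, possibly disconnected, with:
\begin{enumerate}
\item a finite map $t\colon C\to\PP^1$ of degree $d$, whose fibre over $\infty$ is a reduced labelled divisor $Q=q_1+\dots+q_d$;
\item points $p_1,\dots,p_s\in C\setminus Q$, not necessarily distinct;
\item rational functions $x,y$ with $\dv x=\sum a_ip_i-c_1Q$ and $\dv y=\sum b_ip_i-c_2Q$.
\end{enumerate}
We put $\delta=d-\chi(\cO_C)$.
\end{definition}

Covers have no automorphisms. Let $M_\bv$ be their moduli space, with evaluation map
\[
\ev=\bigl((t(p_i))_i,\ (x'(q_j),y'(q_j))_j\bigr)\colon M_\bv\longrightarrow\Aff^s\times T^d .
\]
When the $\Gamma_j$ are distinct, $(t,x,y)$ is birational onto a curve of bounded degree. So $\delta$ is bounded, and this part of $M_\bv$ is of finite type.

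When the $t_i$ are distinct, a cover defines a map $f\colon C\to X$ of class $\beta$. Conversely, the conditions in (Q) account for every intersection of a solution with $F_\infty$ and the divisors $D_v$. These intersections are therefore transverse, and each fibre of $t$ contains at most one intersection with the $D_v$. In particular no component lies in a fibre, and the solution is a cover.

\begin{lemma}\label{lem:dim}
The space $M_\bv$ has dimension at least $2d+s$ at every point.
\end{lemma}

\begin{proof}
The normal sheaf of $t$ is torsion of length $2\delta$, so the data (1) and (2) vary in a smooth space of dimension $2\delta+s$. Requiring two divisors of multidegree zero to be principal imposes at most $2h^1(\cO_C)$ conditions. The choice of $x$ and $y$ adds $2h^0(\cO_C)$ dimensions.
\end{proof}

\subsection{Unobstructedness}

\begin{proposition}\label{prop:etale}
Fix distinct $t_1,\dots,t_s$ and let $\Gamma$ be general. Then $\ev$ is \'etale at every cover over $((t_i),\Gamma)$. For each such cover, $f$ is an embedding and $t$ is unramified at the points $p_i$.
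\end{proposition}

\begin{proof}
Let $D=\sum D_v$, and let $\cN$ be the cokernel of $T_C(-\sum p_i)\to f^*T_X(-\log D)$. The tangent space to $M_\bv$ is $H^0(\cN)$. Since $f^*T_X(-\log D)$ is an extension of $t^*T_{\PP^1}$ by $\cO_C^2$, we have $\chi(\cN)=2d+s$.

The form $dt$ gives a one-dimensional quotient of $\cN$ at each $p_i$. Let $\cN'\subset\cN$ be the common kernel. Then $H^0(\cN')$ is the tangent space to the locus where the $t_i$ are fixed. On this locus, the derivative of the map to $T^d$ is the restriction $H^0(\cN')\to\cN'|_Q$. It is surjective for general $\Gamma$, by generic smoothness. Hence $H^1(\cN'(-Q))\to H^1(\cN')$ is an isomorphism, and Serre duality gives
\[
\operatorname{Hom}(\cN',\omega_C)=\operatorname{Hom}(\cN',\omega_C(Q)).
\]
Multiplication by $t$ therefore preserves this finite-dimensional space. It has no eigenvector, because $t$ is nonconstant on each component. So the space is zero. As $\chi(\cN'(-Q))=0$, we obtain
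\begin{equation}\label{eq:acyclic}
H^0(\cN'(-Q))=H^1(\cN'(-Q))=0 .
\end{equation}
Thus $\ev$ is unramified, and it is \'etale by Lemma~\ref{lem:dim}.

By \eqref{eq:acyclic}, $\cN'$ has no torsion, so $f$ is an immersion away from the $p_i$. At $p_i$ it is transverse to $D$. Every fibre $F$ of $t$ is linearly equivalent to $Q$, so
\begin{equation}\label{eq:fibre}
H^0(\cN')\xrightarrow{\ \sim\ }\cN'|_F .
\end{equation}
Suppose that covers with $f(p)=f(p')$ for some $p\neq p'$ dominate $T^d$. The points $p,p'$ lie in one fibre and are unmarked. By generic smoothness, at a general such cover every section of $\cN'$ preserves the double point. Its values at $p$ and $p'$ then come from a single tangent vector to $X$. This gives at most three dimensions, whereas \eqref{eq:fibre} gives four.

Finally, let $r$ be a local equation of $D$, which is a coordinate on $C$ at $p_i$. If $t$ is ramified at $p_i$, then \eqref{eq:fibre} provides a section with value $r\,\partial_t$ in $\cN'|_{p_i}$. This deformation removes the ramification. So such covers do not dominate $T^d$ either.
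\end{proof}

Consequently the solutions of (Q) are exactly the points of a general fibre of $\ev$, and this fibre is finite and reduced. This is the first assertion of Theorem~\ref{thmA}.

\subsection{Splitting over a disc}

Let $K$ be a complete, algebraically closed, non-archimedean field. Write $\|\cdot\|_\rho$ for the Gauss norm of radius $\rho$ on $K(w)$, and $\mathcal H_\rho$ for the completion. The norm of a polynomial over $K(w)$ is the largest norm of a coefficient.

\begin{lemma}\label{lem:split}
Let $w\colon C\to\PP^1$ be a finite map of degree $d$ from a smooth curve over $K$. Let $x,y$ be rational functions without zeros or poles over $\{|w|<\rho_0\}$. Suppose that the fibre over $0$ consists of $d$ points, where $(x,y)$ takes the values $(\xi_j,\eta_j)$. Suppose also that the $|\xi_j|$ are distinct, and that the $\eta_j$ are units with distinct reductions.

Then the preimage of $\{|w|<\rho_0\}$ is a disjoint union of $d$ copies of this disc, and the characteristic polynomial of $y$ splits into linear factors over $\mathcal H_{\rho_0}$.
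\end{lemma}

\begin{proof}
Let $P_x(w,Z)$ and $P_y(w,Z)$ be the characteristic polynomials of $x$ and $y$ over $K(w)$. We first show, for $\rho\leq\rho_0$:
\begin{center}
$(*)$\quad if the cover splits over $\{|w|<\rho\}$, then $P_y$ splits over $\mathcal H_\rho$.
\end{center}
A unit on a disc has constant absolute value, so $|x|=|\xi_j|$ on the $j$th sheet. By continuity in the radius, the Newton polygon of $P_x$ for $\|\cdot\|_\rho$ has $d$ distinct slopes. Hence $P_x$ has $d$ distinct roots in $\mathcal H_\rho$, and $K(C)\otimes_{K(w)}\mathcal H_\rho\cong\mathcal H_\rho^d$. This proves $(*)$.

Now put $\nu(\rho)=\|P_y(w,Z)-P_y(0,Z)\|_\rho$. This is continuous and tends to $0$ with $\rho$. If $\nu(\rho)<1$, Hensel's lemma factors $P_y$ over the closed disc of radius $\rho$ into linear factors with distinct constant reductions. The cover then splits over that disc. It is therefore enough to show that $\nu(\rho)<1$ for all $\rho<\rho_0$.

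Otherwise, take the first $\rho<\rho_0$ with $\nu(\rho)=1$, and rescale $w$ so that $\rho=1$. The reduction $\tilde P_y$ is monic with coefficients in $\tilde K[w]$. By $(*)$ its roots lie in $\tilde K(w)$, hence in $\tilde K[w]$. Their product is the reduction of the norm of $y$, which is a nonzero constant. So all the roots are constant, contradicting $\nu(1)=1$.
\end{proof}

Call $\Gamma$ \emph{generic} if its $2d$ coordinates are algebraically independent over $\QQ$.

\begin{corollary}\label{cor:noline}
If $\Gamma$ is generic, every morphism $\Aff^1\to\Sym^dT$ passing through $\Gamma$ is constant.
\end{corollary}

\begin{proof}
Such a morphism defines a degree $d$ cover of $\Aff^1$ with two units $x,y$. Choose a valuation on $\QQ(\Gamma)$ satisfying the hypotheses of Lemma~\ref{lem:split}, extend it to the ground field, and complete. The cover splits over every disc. On each sheet $x$ and $y$ are entire units, hence constant.
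\end{proof}

\begin{corollary}\label{cor:bounded}
Consider a cover over $k'((z))$ with all $t_i\in k'[[z]]$ and with $\Gamma\in T^d(k')$ generic. Let $\cC$ be the normalization of $\PP^1_{k'[[z]]}$ in $C$. Then the divisors of $x$ and $y$ on $\cC$ have no vertical components.
\end{corollary}

\begin{proof}
Put $w=1/t$. The functions $x',y'$ define a map $\phi$ from $\{|w|<1\}$ to $\Sym^dT$, which we embed in an affine space over $\CC$. If $\|\phi-\phi(0)\|_\rho=1$ for some $\rho<1$, then rescaling $w$ and reducing gives a nonconstant affine line through $\Gamma$. This is impossible by Corollary~\ref{cor:noline}. So $\|\phi\|_1\leq1$ by continuity. Thus $x^{\pm1}$ and $y^{\pm1}$ are integral over the Gauss valuation ring.
\end{proof}

\section{Floor diagrams and their lifts}\label{sec:floors}

In this section, $|b_i|\leq1$ for all $i$.

\subsection{Stretched conditions}

Let $\Bbbk$ be algebraically closed and let $t_1,\dots,t_s\in\Bbbk$ be distinct. Let $K$ be the field of Puiseux series in $\eps$ over $\Bbbk$, and let $\mathfrak m$ be the maximal ideal of its valuation ring. Take
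\begin{equation}\label{eq:stretch}
\Gamma_j=(\alpha_j\eps^j,\eta_j),\qquad\text{with }\alpha_j,\eta_j\in\Bbbk^*\text{ general.}
\end{equation}
Any given dense open subset of $T^d$ defined over $\Bbbk$ contains such a point, so we may use it to compute the counts.

For $\sigma$ as in Definition~\ref{def:diagram}, put
\begin{equation}\label{eq:y}
\tilde y_j=\eta_j\prod_{\sigma(i)=j}(t-t_i)^{b_i}.
\end{equation}
The function $\tilde y_j/\tilde y_k$ has degree $m_{jk}$. Since $\eta$ is general, it takes the value $1$ at $m_{jk}$ distinct points $\tau_e$, different from $\infty$ and the $t_i$. We index these points by $e\in E_{jk}$. No three of the graphs of the $\tilde y_j$ have a common point. Given weights $\ell_e$, put
\begin{equation}\label{eq:x}
\tilde x_j=\alpha_j\prod_{\sigma(i)=j}(t-t_i)^{a_i}\prod_{e\text{ leaving }j}(t-\tau_e)^{\ell_e}\prod_{e\text{ entering }j}(t-\tau_e)^{-\ell_e}.
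\end{equation}
The balancing condition says that $\tilde x_j\sim\alpha_jt^{c_1}$ at infinity.

\begin{proposition}\label{prop:lift}
Every cover over $K$ satisfying these conditions determines a floor diagram with the following properties. The cover has a nodal model whose special fibre consists of $d$ copies of the $t$-line, glued at the points $\tau_e$ for which $e$ is an elevator. On the $j$th copy, $\eps^{-j}x$ and $y$ reduce to $\tilde x_j$ and $\tilde y_j$.

The number of covers with a given diagram is the multiplicity of that diagram.
\end{proposition}

The dual graph of the special fibre is the graph of floors and elevators, so Theorem~\ref{thmB} follows. Note also that $\delta$ is the number of elevators.

\subsection{Proof of Proposition~\ref{prop:lift}}

We first determine the projection of the curve to the $(t,y)$-surface, and then recover $x$.

\medskip
\noindent\textbf{1. Find the limit of the projection.}
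Put $A=\prod_{b_i=-1}(t-t_i)$ and $B=\prod_{b_i=1}(t-t_i)$. Let $Y$ be the ruled surface with coordinates $(t,y)$, and with fibre coordinate $y'$ near $t=\infty$. Since the $\eta_j$ are distinct, $C$ maps birationally onto the curve in $Y$ defined by
\[
\Phi(t,Z)=A(t)\operatorname{Norm}(Z-y)=\sum_{r=0}^d\Phi_r(t)Z^{d-r}.
\]
The polynomial $\Phi_r$ has degree at most $\deg A+rc_2$, and its coefficient in this degree is prescribed by $\eta$. Moreover $\Phi_0=A$ and $\Phi_d=(-1)^d\eta_1\cdots\eta_dB$. Since $\deg B=\deg A+dc_2$, the polynomials with these properties form an affine space $\mathcal A$ over $\Bbbk$ with
\[
\dim\mathcal A=\sum_{r=1}^{d-1}(\deg A+rc_2)=\tfrac12(d-1)(\deg A+\deg B).
\]

Apply Lemma~\ref{lem:split} to $x',y'$, with $w=1/t$ and $\rho_0=1$. On each sheet $|y'|=1$, so the coefficients of $\Phi$ are integral. By the last assertion of the lemma, $\tilde\Phi$ has all its roots in $\Bbbk(t)$. As $A$ and $B$ are coprime, Gauss's lemma shows that these roots have the form \eqref{eq:y}. This defines $\sigma(i)$ when $b_i\neq0$, and the behaviour at infinity gives $\sum_{\sigma(i)=j}b_i=c_2$.

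The limit curve is thus a nodal union $G=G_1\cup\dots\cup G_d$ of graphs. Its number of nodes is $\sum_{j<k}m_{jk}=\dim\mathcal A$.

\medskip
\noindent\textbf{2. Smooth the nodes independently.}
A tangent vector to $\mathcal A$ at $G$ is a section of $\cO_Y(G)$ vanishing on the curves $y=0$, $y=\infty$ and $t=\infty$. By adjunction, $G_j$ meets the first two in $G_j^2$ points altogether. If the section also vanishes at every node, it has at least $G\cdot G_j+1$ zeros on each $G_j$. It is then a multiple of $\tilde\Phi$, and hence zero.

It follows that the smoothing parameters $\lambda_e$ of the nodes are formal coordinates on $\mathcal A$ at $G$. Near a node $e\in E_{jk}$, write the family as $u_eu_e'=\lambda_e$, where $u_e$ is a coordinate on $G_j$ and $u_e'$ is a coordinate on $G_k$. The polynomials $\Phi$ reducing to $\tilde\Phi$ correspond to the tuples $(\lambda_e)$ in $\mathfrak m$. Let $E$ be the set of nodes with $\lambda_e\neq0$. Normalizing the other nodes gives a nodal model $\cC$ of $C$.

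\medskip
\noindent\textbf{3. Read off the weights.}
Each $p_i$ specializes to a smooth point of some $G_j$, which defines $\sigma$ on the remaining indices. No horizontal zero or pole of $x'$ meets the section $q_j$. So $x$ has valuation $j$ along $G_j$, by \eqref{eq:stretch}.

Near a node $e\in E\cap E_{jk}$, the function $x$ has no horizontal zeros or poles. It is therefore a unit times $\eps^ju_e^{\ell_e}$ for some integer $\ell_e$. Comparing valuations along $G_k$ gives
\[
\ell_e\val(\lambda_e)=k-j,
\]
so $\ell_e>0$. Put $\ell_e=0$ for $e\notin E$. The reduction of $\eps^{-j}x$ on $G_j$ has the divisor and the leading coefficient of \eqref{eq:x}. This gives the balancing condition and the first part of the proposition.

\medskip
\noindent\textbf{4. Count the lifts.}
Fix a floor diagram, with set of elevators $E$. Step 2 gives a formal nodal curve $\cC$ over $\Bbbk[[\lambda_e:e\in E]]$, with sections $p_i$ and $q_j$. Denote its special fibre by $\cC_0$.

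Given units $\gamma=(\gamma_e)_{e\in E}$ on the base, define a line bundle $\mathcal L_\gamma$ on $\cC$ as follows. It equals $\cO(c_1Q-\sum a_ip_i)$ away from the nodes and is trivial near each node. A section consists of functions $h_j$ on the smooth part of $G_j$ and $h_e$ near each $e\in E\cap E_{jk}$, satisfying
\[
h_j=u_e^{\ell_e}h_e,\qquad h_k=\gamma_e\,(u_e')^{-\ell_e}h_e
\]
on the two punctured branches. Call a section \emph{normalized} if it vanishes nowhere and $(h_jt^{-c_1})(q_j)=\alpha_j$ for all $j$.

We claim that, after any local Artinian base change, there is exactly one pair consisting of $\gamma$ and a normalized section. On $\cC_0$ we must take $h_j=\tilde x_j$, which is allowed by balancing, and this determines $\gamma$. Across a small extension, the obstruction to lifting the section lies in $H^1(\cO_{\cC_0}(-Q))$, and the ambiguity lies in $H^0(\cO_{\cC_0}(-Q))=0$. Changing the lift of $\gamma$ changes the obstruction by the boundary map
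\[
\Bbbk^E\longrightarrow H^1(\cO_{\cC_0}(-Q))
\]
of the normalization sequence. This map is an isomorphism, because $\cO_{\PP^1}(-1)$ has no cohomology. The claim follows, and we obtain invertible power series $\gamma_e(\lambda)$.

Now take $\lambda\in\mathfrak m^E$. The functions $\eps^jh_j$ and $\eps^ju_e^{\ell_e}h_e$ glue exactly when
\begin{equation}\label{eq:lambda}
\lambda_e^{\ell_e}=\eps^{k-j}\gamma_e(\lambda)\qquad\text{for all }e\in E\cap E_{jk}.
\end{equation}
They then define a meromorphic function $x$ on the generic fibre. It is algebraic by GAGA, and has the required divisor and values at $Q$. Conversely, by Step 3, a cover with this diagram gives a normalized section and a solution of \eqref{eq:lambda}. So the lifts are in bijection with the solutions of \eqref{eq:lambda}.

Fix power series $\gamma_e^{1/\ell_e}$. For each choice of $\ell_e$th roots of unity $\omega_e$, the system
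\[
\lambda_e=\omega_e\,\eps^{(k-j)/\ell_e}\gamma_e(\lambda)^{1/\ell_e}
\]
is a contraction, and has one solution in $\mathfrak m^E$. Hence there are $\prod_{e\in E}\ell_e$ lifts. \qed

\section{Collisions and Poisson brackets}\label{sec:residues}

When all $|b_i|\leq1$, Theorem~\ref{thmA} follows from Proposition~\ref{prop:lift} by expanding the product. For the general case we split a vector $v$ as $v'+v''$ and let the two boundary points collide. To make this an induction, we refine each count to a differential form in $t_1,\dots,t_s$.

\subsection{Algebraic forms}

Treat $\alpha_j,\eta_j$ as indeterminates, and let $k_0$ be the algebraic closure of $\CC(\alpha,\eta)$. Let $k_1$ be the field of Puiseux series in $\eps$ over $k_0$. Then \eqref{eq:stretch} is a point of $T^d(k_1)$ whose coordinates are algebraically independent over $\CC$. For a cover with distinct $p_i$, define the nonzero scalars
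\[
\mu_i=(x^{b_i}y^{-a_i})(p_i).
\]
For a list of indices $J=(i_1,\dots,i_m)$, put
\[
\Omega_\bv^J=\sum\zeta^{\delta}\,\dlog\mu_{i_1}\wedge\dots\wedge\dlog\mu_{i_m}.
\]
The sum is over covers with evaluation $((t_i),\Gamma)$, defined over the algebraic closure of $k_1(t_1,\dots,t_s)$. It is Galois invariant, so each coefficient of $\zeta$ is a rational $m$-form on $\Aff^s_{k_1}$. For $J=\varnothing$ we recover $\mathsf Z_\bv$.

\begin{lemma}\label{lem:algres}
\begin{enumerate}
\item The form $\Omega_\bv^J$ is regular away from the diagonals $t_i=t_{i'}$.
\item Suppose that $v_1\wedge v_2=1$ and that $J$ avoids $1$ and $2$. Put $\bv'=(v_1+v_2,v_3,\dots,v_s)$. Then
\[
\Res_{t_2=t_1}\Omega_\bv^{(2,J)}=\Omega_{\bv'}^J .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be a local equation of a prime divisor in $\Aff^s_{k_1}$. Expand the covers in Puiseux series in $z$, over the algebraic closure of the function field of this divisor. If $\mu$ has leading term $\mu_0z^r$, then
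\[
\dlog\mu=r\dlog z+\dlog\mu_0+\cdots,
\]
where the omitted terms have positive order in a basis of logarithmic forms. So $\Omega_\bv^J$ has at worst a logarithmic pole, and a cover on which all the $\mu_i$ are units contributes nothing to the residue.

For each cover, take the model $\cC$ of Corollary~\ref{cor:bounded}. After extracting a root of $z$, its special fibre is reduced. Suppose that the section $p_i$ meets no other $p_{i'}$. Near it, $x^{b_i}y^{-a_i}$ has no zeros or poles on the normal surface $\cC$, so $\mu_i$ is a unit. This proves (1). Moreover, as $v_i$ is primitive, some monomial in $x,y$ cuts out the section $p_i$. So $\cC$ is smooth along it.

For (2), take $z=t_2-t_1$. Only covers whose sections $p_1$ and $p_2$ meet can contribute. Since $v_1,v_2$ is a basis, these two sections are locally cut out by monomials, so $\cC$ is smooth there as well. The sections $q_j$ are disjoint, because the $\Gamma_j$ are distinct. Hence the normalization of the special fibre is a cover of type $\bv'$ with general evaluation.

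By Proposition~\ref{prop:etale}, $(t,x,y)$ embeds this normalization away from the marked points. These functions are regular on the special fibre itself, which is therefore smooth. The same proposition shows that $t$ is \'etale at the collision point. There $x^{b_2}y^{-a_2}$ cuts out $p_1$, so it is a unit times $t-t_1$. Thus $\ord_z\mu_2=1$, and the cover contributes the term of its special fibre to the residue.

It remains to see that each cover of type $\bv'$ arises exactly once. Regard it as a point of $M_\bv$ with $p_1=p_2$. Since $t$ is \'etale at $p_1$, the equation $t_1=t_2$ forces $p_1=p_2$ in any infinitesimal deformation. So the fibre of $\ev$ at this point agrees with the fibre for $M_{\bv'}$, and is a reduced point. By Lemma~\ref{lem:dim}, $\ev$ is \'etale there, and the cover deforms uniquely.
\end{proof}

\subsection{Tropical forms}

For $W=(\mathbf a,\mathbf b)\in\ZZ^d\times\ZZ^d$, put
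\[
[W]=\sx^{\mathbf a}\sy^{\mathbf b}\prod_{j<k}f_{jk}^{|\mathbf b_j-\mathbf b_k|/2}.
\]
These elements form a topological basis of $\mathcal R$ over $\QQ[\zeta]$.

Take $W_i=(\mathbf a_i,\mathbf b_i)$ for $i=1,\dots,s$, with $\sum_i\mathbf b_{ij}=c_2$ for all $j$. We extend the construction of Section~\ref{sec:floors}. Put $\tilde y_j=\eta_j\prod_i(t-t_i)^{\mathbf b_{ij}}$, and let $E_{jk}$ index the $\frac12\sum_i|\mathbf b_{ij}-\mathbf b_{ik}|$ solutions $\tau_e$ of $\tilde y_j/\tilde y_k=1$. For weights $\ell_e\geq0$, define $\tilde x_j$ by \eqref{eq:x}, with the first product replaced by $\prod_i(t-t_i)^{\mathbf a_{ij}}$. Call the weights \emph{balanced} if $\tilde x_j\sim\alpha_jt^{c_1}$ at infinity for all $j$. Set
\[
\tilde\mu_i=\prod_{j=1}^d\bigl(\tilde x_j^{\,\mathbf b_{ij}}\tilde y_j^{-\mathbf a_{ij}}\bigr)(t_i),\qquad
\tilde\Omega^J([W_1],\dots,[W_s])=\sum_{\ell\text{ balanced}}\ \prod_{\ell_e>0}(\zeta\ell_e)\ \bigwedge_{i\in J}\dlog\tilde\mu_i .
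\]
If the condition on the $\mathbf b_{ij}$ fails, the form is defined to be zero.

Extend $\tilde\Omega^J$ multilinearly to $\mathcal R^s$. Only finitely many terms contribute, since an element of $\mathcal R$ is supported in finitely many translates of a fixed strictly convex cone. Each point of $E_{jk}$ accounts for one factor $f_{jk}$, so
\begin{equation}\label{eq:coefficient}
\tilde\Omega^\varnothing(\varphi_1,\dots,\varphi_s)=\text{the coefficient of }(\sx_1\cdots\sx_d)^{c_1}(\sy_1\cdots\sy_d)^{c_2}\text{ in }\varphi_1\cdots\varphi_s .
\end{equation}

\begin{lemma}\label{lem:tropres}
If $J$ avoids $1$ and $2$, then
\[
\Res_{t_2=t_1}\tilde\Omega^{(2,J)}(\varphi_1,\varphi_2,\varphi_3,\dots,\varphi_s)=\tilde\Omega^J(\{\varphi_1,\varphi_2\},\varphi_3,\dots,\varphi_s).
\]
\end{lemma}

\begin{proof}
We may take $\varphi_i=[W_i]$. Put $z=t_2-t_1$. For a pair $j<k$, write $r_i=\mathbf b_{ij}-\mathbf b_{ik}$ and
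\[
n_{jk}=\tfrac12\bigl(|r_1|+|r_2|-|r_1+r_2|\bigr),\qquad \kappa_{jk}=\tfrac12\bigl(|r_1|r_2-r_1|r_2|\bigr).
\]
Both vanish unless $r_1r_2<0$, in which case $n_{jk}=\min(|r_1|,|r_2|)$ and $\kappa_{jk}=|r_1|r_2$. Put $\langle W_1,W_2\rangle=\mathbf a_1\cdot\mathbf b_2-\mathbf b_1\cdot\mathbf a_2$ and $\dot f_{jk}=\sx_j\,\partial f_{jk}/\partial\sx_j$. The Leibniz rule gives
\begin{equation}\label{eq:bracket}
\{[W_1],[W_2]\}=[W_1+W_2]\,\prod_{j<k}f_{jk}^{n_{jk}}\cdot\Bigl(\langle W_1,W_2\rangle+\sum_{j<k}\kappa_{jk}\frac{\dot f_{jk}}{f_{jk}}\Bigr).
\end{equation}

As $z\to0$, exactly $n_{jk}$ of the points $\tau_e$ with $e\in E_{jk}$ tend to $t_1$. Call these \emph{absorbed}. The others tend to the points associated with $(W_1+W_2,W_3,\dots,W_s)$. At an absorbed point, $(\tau_e-t_1)^{r_1}(\tau_e-t_2)^{r_2}$ is a unit whose reduction is not $1$, since $\eta$ is generic. It follows that the smaller of $\ord_z(\tau_e-t_1)$ and $\ord_z(\tau_e-t_2)$ is $1$, and that
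\[
\ord_z(\tau_e-t_2)=\max\bigl(1,|r_1|/|r_2|\bigr).
\]
This point contributes the factor $(t_2-\tau_e)^{\ell_er_2}$ to $\tilde\mu_2$. Therefore
\[
\ord_z\tilde\mu_2=\langle W_1,W_2\rangle+\sum_{j<k}\ \sum_{e\in E_{jk}\text{ absorbed}}\ell_e\,\frac{\kappa_{jk}}{n_{jk}} .
\]

For $i\geq3$, $\tilde\mu_i$ is a unit. It tends to the corresponding quantity for the merged data, in which $[W_1+W_2]$ is multiplied by $(\sx_j/\sx_k)^{\ell_e}$ for each absorbed point. Now sum over the weights of the absorbed points, with the factors $\zeta\ell_e$ and the factor $\ord_z\tilde\mu_2$. The result is the right side of \eqref{eq:bracket}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

We prove that, for all $\bv$ and all $J$,
\begin{equation}\label{eq:forms}
\Omega_\bv^J=\tilde\Omega^J(\theta_{v_1},\dots,\theta_{v_s})+\text{terms of positive order in }\eps .
\end{equation}
The theorem is the case $J=\varnothing$, by \eqref{eq:coefficient}. We use induction on $\sum_i\max(|b_i|-1,0)$.

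If this sum is zero, apply Proposition~\ref{prop:lift}, with $\Bbbk$ the algebraic closure of $k_0(t_1,\dots,t_s)$. For each lift of a diagram, $\mu_i$ has leading coefficient $\tilde\mu_i$ as a series in $\eps$. This gives \eqref{eq:forms}.

Now consider $\bv'=(v,v_3,\dots,v_s)$, where $v=(a,b)$ and $|b|\geq2$. By Weil reciprocity, the product of all the $\mu_i$ depends only on $\Gamma$. The product of all the $\tilde\mu_i$ is likewise constant, since the tame symbols at $\tau_e$ on its two floors cancel. On both sides of \eqref{eq:forms}, the logarithmic differential attached to $v$ is thus minus the sum of the others. So we may assume that $J$ avoids the index of $v$.

Let $v=v_1+v_2$ be the decomposition defining $\theta_v$, and put $\bv=(v_1,v_2,v_3,\dots,v_s)$. By induction, \eqref{eq:forms} holds for $\bv$ and the list $(2,J)$. By Lemma~\ref{lem:algres}(1), the only denominators in $\Omega_\bv^{(2,J)}$ are products of the $t_i-t_{i'}$. Hence the residue along $t_2=t_1$ commutes with expansion in $\eps$. Taking this residue, and applying Lemmas~\ref{lem:algres}(2) and~\ref{lem:tropres}, gives \eqref{eq:forms} for $\bv'$ and $J$. \qed

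\section{Virtual contributions}\label{sec:virtual}

The invariants $L_g$ do not depend on the position of the conditions. We choose the conditions to be general, with $\Gamma$ generic. Translating $t$ by a constant preserves the notion of a cover and fixes $\Gamma$. So we may also assume that every solution is transverse to $F_0$.

\subsection{Excluding degenerate maps}

\begin{lemma}\label{lem:degenerate}
Let $C'\to X$ be a stable logarithmic map satisfying the conditions. Then one component of $C'$ maps isomorphically onto a connected solution of \textup{(Q)}, and the other components are contracted.
\end{lemma}

\begin{proof}
Pull back to the standard logarithmic point. The dual graph then maps to $\mathbb R^3$ as a balanced tropical curve, with coordinates $\val x,\val y,\val t$. Each component carries rational functions $x,y,t$, whose orders at the special points are the directions of the adjacent edges. A monomial with slope zero along an edge has the same value on both sides of the node.

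Call $-\val t$ the \emph{height}. The legs $p_i$ have height zero. Along the leg $q_j$ we have $\val x'=\val y'=0$, and $(x',y')$ has value $\Gamma_j$. We claim that each leg $q_j$ continues down to the origin as a straight strand with these properties, and that all other edges of positive height are contracted.

Suppose this is known above height $H>0$, and consider the subgraph at height $H$. A vertex that meets no strand from above has no upward edges. By balancing it has no downward edges, so it is balanced within the subgraph. By connectedness, every component of the subgraph meets a strand. The maximum principle gives $\val x'=\val y'=0$ on the whole subgraph, so its edges are contracted. On a component of $C'$ that meets a strand, $x'$ and $y'$ are therefore units away from $t=0$. By Corollary~\ref{cor:noline}, applied to a subset of $\Gamma$, they are constant. Hence this component meets just one strand, which continues downwards. The claim follows by descending induction.

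The strands end on components that are not contained in the boundary. Their union $C''$ has degree $d$ over $\PP^1$, and its fibre at infinity is $\Gamma$. All other components lie in fibres of $t$.

Fix $\tau\in\Aff^1$, and consider the vertices whose components lie over $\tau$. There the function $(\val x,\val y)$ is harmonic, and it vanishes at the neighbouring vertices of $C''$. The only leg on which it can have nonzero slope is $p_i$, when $\tau=t_i$. By the maximum principle it vanishes if $\tau\notin\{t_i\}$, and takes values in $\mathbb R_{\geq0}v_i$ if $\tau=t_i$. So the orders of $(x,y)$ at the points of $C''$ over $t_i$ are non-negative multiples of $v_i$. By balancing they sum to $v_i$, and since $v_i$ is primitive, exactly one is nonzero.

The normalization of $C''$ is thus a cover of type $\bv$. By Proposition~\ref{prop:etale} it is embedded in $X$. Its class is $\beta$, so the remaining components are contracted, and its image is connected because $C'$ is.
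\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}

Fix a connected solution $C$ of genus $g$, and one of the $d!$ labellings of $C\cap F_0$. Since $C$ is transverse to the boundary, its logarithmic and ordinary normal bundles both equal $\cN$, and $\deg\cN=2g-2+n$. By Lemma~\ref{lem:degenerate}, the maps of genus $g+h$ that satisfy the conditions and have image $C$ are parametrized by
\[
\mathcal M_h=\overline{\mathcal M}_{g+h}(C\,|\,\partial C,[C]),
\]
the space of degree one logarithmic maps $\phi\colon C'\to C$.

For such a map, $H^0(C',\phi^*\cN)=H^0(C,\cN)$. By Proposition~\ref{prop:etale}, this maps isomorphically onto the normal space of the conditions. So every infinitesimal deformation satisfying the conditions still factors through $C$. Thus $\mathcal M_h$ is an open and closed substack of the locus cut out by the conditions. If $\pi$ denotes its universal curve, the excess obstruction bundle is $R^1\pi_*\phi^*\cN$, of rank $2h$. The contribution of $C$ is therefore
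\[
I_h=\int_{[\mathcal M_h]^{\mathrm{vir}}}c_{2h}(R^1\pi_*\phi^*\cN)=\int_{[\mathcal M_h]^{\mathrm{vir}}}c_{2h}(-R\pi_*\phi^*\cN).
\]
For ordinary stable maps to $C$, Pandharipande \cite[Theorem 3]{Pa99} evaluates these integrals as
\[
\sum_{h\geq0}I_h\,u^{2h}=\Bigl(\frac{\sin(u/2)}{u/2}\Bigr)^{\deg\cN}.
\]
The relative points do not change the answer. Indeed, logarithmic and relative invariants of $(C,\partial C)$ agree \cite{AMW14}. By the gluing formula of \cite{BP08}, removing a relative point in degree one multiplies the series by that of $(\PP^1,\infty)$ with trivial normal bundle. The latter series is $1$, because $\lambda_h^2=0$ for $h>0$.

Multiplying by $u^{2g-2+n}$, and summing over $C$ and the labellings, proves the theorem. \qed

\section{Examples}\label{sec:examples}

\subsection{Space curves}

For $\PP^3$, each floor carries exactly one vector $(0,1)$, and all $m_{jk}$ equal $1$. Theorem~\ref{thmB} becomes
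\[
N_g=d!\sum\frac{d!}{n_1!\cdots n_d!}\prod_e\ell_e,\qquad n_j=1+\mathrm{in}_j-\mathrm{out}_j .
\]
The sum is over connected simple graphs on $\{1,\dots,d\}$ with $d+g-1$ edges and positive weights $\ell_e$, such that all $n_j\geq0$. Some values are:
\begin{center}
\begin{tabular}{c|cccccc}
\toprule
$(d,g)$&$(1,0)$&$(2,0)$&$(3,0)$&$(4,0)$&$(4,1)$&$(5,2)$\\
\midrule
$N_g$&$1$&$2$&$36$&$2304$&$144$&$3600$\\
\bottomrule
\end{tabular}
\end{center}

For $(d,g)=(4,1)$, the edges $12$, $23$, $24$ have weight $1$, and the edge $34$ has weight $1$ or $2$. This gives $N_1=24\,(4+2)=144$.

As a check, an elliptic quartic with a fixed section at infinity is cut out by two quadrics in $t,x,y$ with fixed quadratic parts. Under scaling, six of the free coefficients have weight $1$ and two have weight $2$. Fixing the norms of $x$ and $y$ imposes two equations in each of the weights $1,2,3,4$. The weighted B\'ezout number is $24^2/2^2=144$.

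\subsection{An example in every genus}

In $(\PP^1)^3$, take $d=2$ and $c=0$, with $g+1$ copies of each of $(\pm1,0)$ and $(0,\pm1)$. Then $m_{12}=g+1$. In genus $g$ every edge is an elevator. Balancing forces all weights to be $1$, and determines $\sigma$ on the vectors $(\pm1,0)$. The remaining choices give
\[
N_g=\sum_r\binom{g+1}{r}^2=\binom{2g+2}{g+1}.
\]

This can be seen directly. The quadratic equations of $x$ and $y$ over $\CC(t)$ are fixed, apart from their middle coefficients $U$ and $V$. These are polynomials of degree $g+1$ with prescribed leading terms. After rescaling, equality of the discriminants says that $U^2-V^2$ is a given polynomial of degree $2g+2$. A solution is a choice of $g+1$ of its roots for the factor $U-V$.

\subsection{A Poisson bracket}

Let $d=2$ and write $f=f_{12}$. Formula \eqref{eq:bracket} gives
\[
\theta_{(1,2)}=\{\theta_{(1,1)},\theta_{(0,1)}\}=f\,(\sx_1\sy_1^2+\sx_2\sy_2^2)+(f-1)(\sx_1+\sx_2)\,\sy_1\sy_2 .
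\]
The coefficient of $\sx_1\sx_2\sy_1^3\sy_2^3$ in $\theta_{(1,2)}^2\theta_{(0,1)}^2$ is $4+2\zeta$. Since $(1,2),(0,1)$ is a basis of $\ZZ^2$, this is the degree two problem in $\PP^3$ in different coordinates. Its solutions are four pairs of lines and two conics, in agreement with the table.

\end{document}
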